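\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\ii}{\mathrm i}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{prop}[Thm]{Proposition}
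\newtheorem{lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title[McKean--Vlasov Dynamics with Finite-Dimensional Common Noise]{On the Strong Feller Property and Ergodicity of McKean--Vlasov Dynamics with Finite-Dimensional Common Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a McKean--Vlasov diffusion on the torus $\TT^d$ subject to an idiosyncratic noise and to a common noise made of finitely many Brownian motions. Its conditional law is a Markov process in the space of probability measures. Under a Lie bracket condition, which two Brownian motions can satisfy in every dimension, we prove that this process is strong Feller at every positive time. We then show that its transition probabilities are mutually equivalent and converge exponentially fast in total variation, uniformly in the initial state, to a unique invariant measure. The interaction is an arbitrary smooth convolution plus an arbitrary analytic kernel, and both noises may be arbitrarily weak. In particular, the results hold in the regimes where the deterministic equation has several equilibria. Finally, we obtain propagation of chaos in law, uniformly in time and with a polynomial rate.
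\end{abstract}

\maketitle

\section{Introduction}

Large systems of weakly interacting particles model the synchronization of oscillators, the formation of opinions, biological aggregation, and the players of a mean field game. When the particles are shaken independently, their empirical distribution follows a deterministic nonlinear Fokker--Planck equation in the limit of a large population. This equation often has several equilibria \cite{Daw,CGPS}, although each finite system has only one stationary law. In many applications the particles also share a random environment, called a common noise \cite{CD}. Their limiting distribution is then a Markov process. One may hope that the common noise regularizes this process and makes it ergodic, as a Brownian forcing does for an ordinary differential equation. The obstacle is that the state space has infinite dimension, while the environment usually consists of a few Brownian motions.

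\subsection{The Stochastic McKean--Vlasov Equation}

Let $d\ge1$, let $\TT^d=(\R/2\pi\ZZ)^d$, and let $\cP$ be the set of probability measures on $\TT^d$ with the weak topology. A typical particle obeys
\begin{equation}\label{SDE}
dX_t=b(X_t,\mu_t)\,dt+\sqrt{2\kappa}\,dB_t+\sum_{j=1}^m\sigma_j(X_t)\circ dW^j_t,\qquad \mu_t=\mathrm{Law}(X_t\,|\,W).
\end{equation}
Here $\kappa>0$, the idiosyncratic noise $B$ and the common noise $W=(W^1,\dots,W^m)$ are Brownian motions, and $X_0$, $B$, $W$ are independent. The conditional law solves
\begin{equation}\label{SPDE}
d\mu=\big(\kappa\Delta\mu-\na\cdot(\mu\, b(\cdot,\mu))\big)\,dt-\sum_{j=1}^m\na\cdot(\sigma_j\mu)\circ dW^j .
\end{equation}
We denote by $P_t(\mu,\cdot)$ the law of $\mu_t$ when $\mu_0=\mu$. Two assumptions are in force throughout the paper.
\begin{enumerate}
\item[\textbf{(B)}] The drift is $b(x,\mu)=\int_{\TT^d}\big(b_0(x,y)+b_1(x-y)\big)\,\mu(dy)$, where $b_0$ is real analytic and $b_1$ is $C^\infty$.
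\item[\textbf{(H)}] The vector fields $\sigma_1,\dots,\sigma_m$ are trigonometric polynomials, and the Lie algebra they generate consists of all trigonometric polynomial vector fields.
\end{enumerate}

\begin{rem}\label{rem:example}
Condition (H) is unchanged when the $\sigma_j$ are multiplied by any $\varepsilon>0$. It can be met with $m=2$ in every dimension. It suffices to take for $\sigma_1$ a constant field with rationally independent components, and
\begin{equation}\label{example}
\sigma_2=\sum_{j=1}^d\Big((\sin x_j+\sin 2x_j)\,\pa_j+\sum_{a\ne j}\sin\big((a+2)x_j\big)\,\pa_a\Big);
\end{equation}
see Appendix \ref{app:lie}. On the circle these fields are $1$ and $\sin x+\sin 2x$.
\end{rem}

\subsection{Literature on Regularization by a Common Noise}

The search for a noise that regularizes dynamics on spaces of measures is motivated in part by uniqueness questions for mean field games \cite{Del}. Diffusions on such spaces were built in \cite{vRS,DS}, among other works. Marx \cite{Marx} proved a Bismut--Elworthy inequality for a class of observables of a diffusion on the measures of the circle. Delarue and Hammersley \cite{DH} constructed a strong Feller semigroup on the measures of the real line, with a Lipschitz estimate that is integrable at small times. Both smoothing results use infinitely many Brownian motions and rely on the quantile representation, which is special to dimension one.

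As for the long-time behavior, uniqueness of the invariant measure was obtained in \cite{ABKO} for an infinite-dimensional noise added to the Fokker--Planck equation. That noise does not preserve $\cP$. For a finite-dimensional common noise, the closest results that we know are those of Maillet \cite{Mai} and of Delarue, Tanr\'e and Maillet \cite{DTM}. They concern constant fields $\sigma_j$ in Euclidean space. In the presence of a phase transition they restore uniqueness when the interaction attracts the particles to their conditional mean and the idiosyncratic noise is small or absent. Without common noise, weak propagation of chaos holds uniformly in time under stability conditions \cite{DT}, and it can fail beyond a phase transition \cite{BGP}.

The general theory of hypoelliptic equations in infinite dimension gives densities for finite-dimensional projections and the asymptotic strong Feller property \cite{BT,HM06,HM11,GH}. It does not give the strong Feller property. The latter was proved in \cite{EH} for a noise acting on all but finitely many modes, and its link with null controllability is exploited in \cite{LX}.

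\subsection{Main Results}

We address three questions which, to our knowledge, have remained open for general interactions. The first was open even for $b=0$.
\begin{enumerate}
\item[(I)] Can finitely many common Brownian motions make \eqref{SPDE} strong Feller on $\cP$?
\item[(II)] Can an arbitrarily weak noise of this kind restore ergodicity, with no structural condition on the interaction and no restriction on $\kappa$?
\item[(III)] Is propagation of chaos then uniform in time?
\end{enumerate}
Under (B) and (H), the answer to each is yes.

\step{The Strong Feller Property.} For every $t>0$, the map $\mu\mapsto P_t(\mu,\cdot)$ is continuous from the weak topology to the total variation norm (Theorem \ref{thm:SF}). We know of no earlier Fokker--Planck dynamics with this property in dimension $d\ge2$, nor of one driven by finitely many Brownian motions in any dimension.

Part of the proof resembles the uniqueness argument of Abdo, Hu and Lin \cite{AHL} for the stochastic Nernst--Planck--Navier--Stokes system, whose densities also feel the noise only through transport. Building on \cite{GMR,BKS}, they shift the noise so as to damp finitely many modes of the difference of two solutions, and they remove the other modes by the generalized Poincar\'e inequality. Their shift acts on the velocity alone, so the densities must be damped by a large diffusivity, and the two solutions meet only at $t=\infty$. We apply a similar splitting to the transported density itself, in the infinitesimal form of \cite{HM06}, and we let the number of controlled modes grow.

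The main estimate shows that the frequencies $|k|\le N$ of a perturbation can be suppressed by a shift of $W$ of size $e^{CN\log N}$. Diffusion suppresses the higher frequencies in a time of order $N^{-2}$. On the $n$-th of a sequence of time windows, of length $n^{-3/2}$, we take $N=n^{4/5}$. Each window halves the perturbation at a cost $e^{o(n)}$. Both the total cost and the total time are then finite. This scheduling is modeled on that of Lebeau and Robbiano \cite{LR}.

The bound on the cost comes from a H\"ormander estimate in finite dimension whose exponent is linear in the length of the brackets (Theorem \ref{thm:horm}). Iterating Norris's lemma would give an exponent that is exponential in this length, which would not suffice. We use instead a stochastic Taylor expansion, as in \cite{KS}, the inequality of Carbery and Wright \cite{CW}, and a determinant argument known in sequential regression as the elliptical potential lemma \cite{APS}.

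\step{Exponential Ergodicity.} There is a unique invariant measure $\pi$. It has full support, it is equivalent to every $P_t(\mu,\cdot)$, and
\[
\sup_{\mu\in\cP}\|P_t(\mu,\cdot)-\pi\|_{\TV}\le Ce^{-\gamma t}
\]
(Theorem \ref{thm:erg}). This applies, for example, to the Kuramoto model $b_1(x)=-\lambda\sin x$ for every $\lambda$, including the range $\lambda>2\kappa$ in which the deterministic equation has a continuum of equilibria.

\step{Uniform Propagation of Chaos.} The law of the empirical measure of $N$ particles stays within $CN^{-\theta}$ of the law of the solution of \eqref{SPDE} for all times (Theorem \ref{thm:chaos}).

\begin{rem}
Neither $\kappa>0$ nor (H) can simply be dropped. If $\kappa=0$, Dirac masses and absolutely continuous measures form two invariant classes, the second of which is dense, so the strong Feller property fails. If $b=0$ and the $\sigma_j$ are constant, the moduli of the Fourier coefficients of $\mu_t$ are deterministic, and it fails again. If $b_0=0$ and the $\sigma_j$ are divergence-free, the Lebesgue measure is an absorbing state.
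\end{rem}

\begin{rem}
We do not prove a Lipschitz estimate such as that of \cite{DH}, and we draw no conclusion about uniqueness for mean field games. The constants $C,\gamma,\theta$ are not explicit.
\end{rem}

\subsection{Organization of the Paper}

Section \ref{sec:pre} fixes the notation and proves two weighted inequalities. Section \ref{sec:reg} shows that the conditional law becomes positive and analytic. The strong Feller property is established in Section \ref{sec:SF}, ergodicity in Section \ref{sec:erg}, and propagation of chaos in Section \ref{sec:chaos}. Appendix \ref{app:horm} contains the quantitative H\"ormander estimate, and Appendix \ref{app:lie} the Lie algebra computations.

\section{Preliminaries}\label{sec:pre}

Unless otherwise stated, constants denoted by $C$ depend only on $d$, $\kappa$, $b$ and the $\sigma_j$, and may vary from line to line.

\step{Functional Settings.} The Lebesgue measure on $\TT^d$ is normalized, and measures are identified with their densities. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2$, and $\Pi_N$ for the projection onto the frequencies $|k|\le N$. A trigonometric polynomial has degree at most $N$ if it is fixed by $\Pi_N$. For an even function $\omega:\ZZ^d\to\R$ we set
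\[
\|f\|_\omega^2=\sum_k e^{2\omega(k)}|\hat f_k|^2,
\]
with scalar product $\langle\cdot,\cdot\rangle_\omega$. When $\omega(k)=r|k|$ with $r\in\R$, we write $\|f\|_r$. The Wasserstein distances on the compact space $\cP$ are $\cW_1\le\cW_2$. The total variation norm is the dual of the supremum norm, so two probability measures are at distance at most $2$.

\step{The Operators.} For a vector field $Y$ let $G_Yf=-\na\cdot(Yf)$, so that $[G_Y,G_Z]=-G_{[Y,Z]}$. Put
\[
G_j=G_{\sigma_j},\qquad \cA=\kappa\Delta+\frac12\sum_jG_j^2,\qquad \cB(f)=-\na\cdot(f\,b[f]),
\]
where $b[f]=b(\cdot,f\,dx)$ is extended linearly to $f\in L^2$. The It\^o form of \eqref{SPDE} is
\begin{equation}\label{ito}
d\mu=(\cA\mu+\cB(\mu))\,dt+\sum_jG_j\mu\,dW^j.
\end{equation}
We denote by $k_0$ the largest degree of the $\sigma_j$. For a word $w=(j_0,\dots,j_q)$ in the letters $1,\dots,m$, of length $|w|=q+1$, we set $\sigma_w=[\sigma_{j_q},[\dots,[\sigma_{j_1},\sigma_{j_0}]\dots]]$.

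\begin{lem}\label{lem:weights}
There are $r_0\in(0,1]$ and $C$ such that, for every even $r_0$-Lipschitz function $\omega$,
\begin{gather}
\|G_jf\|_\omega\le C(\|f\|_\omega+\|\na f\|_\omega),\label{Gbound}\\
2\langle\cA f,f\rangle_\omega+\sum_j\|G_jf\|_\omega^2\le-\tfrac32\kappa\|\na f\|_\omega^2+C\|f\|_\omega^2.\label{coercive}
\end{gather}
If moreover $\omega$ is subadditive and $0\le\omega(k)\le r_0|k|$, then
\begin{equation}\label{product}
\|f\,b[g]\|_\omega\le C\|f\|_\omega\|g\|_\omega.
\end{equation}
\end{lem}

\begin{proof}
Let $\Theta$ be the Fourier multiplier $e^\omega$, and let $\tilde G_j=\Theta G_j\Theta^{-1}$. The Fourier matrix of $\tilde G_j-G_j$ has entries
$-\ii k\cdot\hat\sigma_j(k-l)\,(e^{\omega(k)-\omega(l)}-1)$. They vanish for $|k-l|>k_0$ and are bounded by $Cr_0|k|$. Hence $\tilde G_j-G_j$ and its adjoint map $H^1$ to $L^2$ with norm at most $Cr_0$. This gives \eqref{Gbound}. Since $G_j+G_j^*$ is multiplication by $-\na\cdot\sigma_j$, the left side of \eqref{coercive} equals, with $F=\Theta f$,
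\[
-2\kappa\|\na F\|^2+\sum_j\langle\tilde G_jF,(\tilde G_j+\tilde G_j^*)F\rangle
\le-2\kappa\|\na F\|^2+C\|F\|_{H^1}\big(r_0\|F\|_{H^1}+\|F\|\big).
\]
Taking $r_0$ small yields \eqref{coercive}.

Decrease $r_0$ so that it is below the radius of analyticity of $b_0$. Then $\sum_ke^{\omega(k)}|\widehat{b[g]}_k|\le C\|g\|+\|b_1\|\,\|g\|_\omega$, by the Cauchy--Schwarz inequality for the convolution part. Subadditivity and Young's convolution inequality give \eqref{product}.
\end{proof}

\step{Stochastic Settings.} Let $(\cF_t)$ be the augmented filtration of $W$. The coefficients of \eqref{SDE} are Lipschitz, so the following facts are classical \cite{KX,CD,CG}. For every $\mu\in\cP$ there is a unique solution. The process $(\mu_t)$ is $(\cF_t)$-adapted, continuous in $\cP$ and Markov, and it solves \eqref{ito} in the sense of distributions. Two solutions driven by the same $W$ satisfy
\begin{equation}\label{stab}
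\E\,\cW_2(\mu_t,\nu_t)^2\le e^{Ct}\,\cW_2(\mu_0,\nu_0)^2.
\end{equation}
We write $P_t\Phi(\mu)=\int\Phi\,dP_t(\mu,\cdot)$.

\section{Regularity of the Conditional Law}\label{sec:reg}

The strong Feller property will require only bounds in probability, provided that they are uniform in the initial measure.

\begin{prop}\label{prop:reg}
Almost surely, $\mu_s$ is a smooth positive function for all $s>0$. Moreover, for every $t>0$ and $\eta\in(0,1)$, there are $R\ge1$, $r\in(0,r_0]$ and $0<t_0<t_1\le t$ such that the compact convex set
\begin{equation}\label{defS}
\cS=\Big\{f:\ \int f=1,\quad \|f\|_r\le R,\quad \|f\|_{C^2}\le R,\quad f\ge\frac1R\Big\}
\end{equation}
satisfies $\PP(\mu_s\in\cS\text{ for all }s\in[t_0,t_1])\ge1-\eta$ for every $\mu_0\in\cP$.
\end{prop}

\begin{proof}
The proof has two steps.

\step{Step 1. Smoothness and positivity.} Let $\varphi_s$ be the stochastic flow of $d\varphi=\sum_j\sigma_j(\varphi)\circ dW^j$. Almost surely, $\varphi_s$ and $\varphi_s^{-1}$ are continuous in $s$ with values in every $C^k$ \cite{Kun}. By the It\^o--Wentzell formula, $Y_s=\varphi_s^{-1}(X_s)$ solves
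\[
dY_s=\big(D\varphi_s^{-1}\,b(\cdot,\mu_s)+\kappa\Delta\varphi_s^{-1}\big)(\varphi_s(Y_s))\,ds+\sqrt{2\kappa}\,(D\varphi_s^{-1})(\varphi_s(Y_s))\,dB_s.
\]
Given $W$, this is a uniformly elliptic diffusion on $[0,t]$ with coefficients continuous in time. The field $b(\cdot,\mu)$ is bounded in each $C^k$ uniformly in $\mu$. Thus the ellipticity constant and the spatial derivatives of the coefficients are controlled by $\varphi$ alone. The classical derivative bounds and the Gaussian lower bound for fundamental solutions \cite{Fri,Aro} now give, for each $k$,
\begin{equation}\label{smooth}
\sup_{t/2\le s\le t}\big(\|\mu_s\|_{C^k}+\|1/\mu_s\|_{L^\infty}\big)\le\Xi_{k,t},
\end{equation}
where $\Xi_{k,t}$ is almost surely finite and does not depend on $\mu_0$. By interpolation, $\mu_s$ is continuous in every $C^k$ for $s>0$, so \eqref{ito} holds in $L^2$ at positive times. Choose $R_0\ge1$ such that $\PP(\Xi_{2,t}>R_0)\le\eta/2$.

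\step{Step 2. Analyticity.} We use a growing exponential weight, as in \cite{FT}. Let $T\le\min(r_0,t/2)$ and $\ell\ge1$. For $t/2\le s\le t/2+T$ put
\[
\omega_s(k)=(s-t/2)\min(|k|,\ell),\qquad Z_s=\|\mu_s\|^2_{\omega_s}.
\]
These weights are bounded and satisfy all the hypotheses of Lemma \ref{lem:weights}. In It\^o's formula for $Z_s$, the time derivative of the weight contributes at most $2\|\mu_s\|_{\omega_s}\|\na\mu_s\|_{\omega_s}$. The nonlinearity contributes at most $C\|\mu_s\|_{\omega_s}^2\|\na\mu_s\|_{\omega_s}$. By \eqref{coercive},
\[
dZ_s\le C(Z_s+Z_s^2)\,ds+dM_s,
\]
where $M$ is a continuous local martingale and $C$ is independent of $\ell$. Stopping when $Z$ reaches $R^2$, with $R>R_0$, we find
\[
\PP\Big(\|\mu_{t/2}\|\le R_0,\ \sup_{t/2\le s\le t/2+T}Z_s\ge R^2\Big)\le\frac{R_0^2}{R^2}+2CR^2T.
\]
Choose $R$ large and then $T$ small, so that the right side is at most $\eta/2$. Letting $\ell\to\infty$ proves the claim with $r=T/2$, $t_0=(t+T)/2$ and $t_1=t/2+T$.
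\end{proof}

\section{The Strong Feller Property}\label{sec:SF}

\begin{Thm}\label{thm:SF}
Assume \textup{(B)} and \textup{(H)}, and let $\kappa>0$. For every $t>0$ and $\eta\in(0,1)$ there is $C_{t,\eta}$ such that
\[
\|P_t(\mu,\cdot)-P_t(\nu,\cdot)\|_{\TV}\le8\eta+C_{t,\eta}\,\cW_2(\mu,\nu)\qquad\text{for all }\mu,\nu\in\cP.
\]
In particular, $\mu\mapsto P_t(\mu,\cdot)$ is continuous in total variation, and $P_t\Phi$ is continuous on $\cP$ for every bounded Borel function $\Phi$.
\end{Thm}

Fix $t$ and $\eta$, and take $R,r,t_0,t_1,\cS$ from Proposition \ref{prop:reg}. In this section constants may depend on $R$ and $r$, but never on the integer $n$ below or on the initial measure. Distances and Lipschitz constants refer to the $L^2$ norm.

Let $\chi:[0,\infty)\to[0,1]$ be smooth, compactly supported and equal to $1$ on $[0,16R^2]$. By \eqref{product}, the map $\tilde\cB(f)=\chi(\|f\|^2)\cB(f)$ is smooth from $L^2$ to $H^{-1}$, with bounded derivatives of each order. For a large integer $n$ we set
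\begin{equation}\label{param}
\tau_n=n^{-3/2},\qquad N=n^{4/5},\qquad L=L_n=n^2.
\end{equation}
Let $E_n$ be the space of real trigonometric polynomials of degree at most $L$ and mean zero. On the affine space $1+E_n$ consider the Galerkin system
\begin{equation}\label{gal}
dv=\Pi_L\big(\cA v+\tilde\cB(v)\big)\,ds+\sum_j\Pi_LG_jv\,dW^j,
\end{equation}
and put $Q_n\psi(v_0)=\E\psi(v_{\tau_n})$. Finally, define the convex set and the stopping time
\[
U_n=\{v\in1+E_n:\ \dist(v,\Pi_L\cS)\le e^{-n/20}\},\qquad \zeta=\inf\{s\ge t_0:\ \mu_s\notin\cS\}.
\]
Theorem \ref{thm:SF} rests on the next two statements.

\begin{prop}\label{prop:window}
For all large $n$, and every Lipschitz function $\psi$ on $1+E_n$ with $|\psi|\le1$,
\[
\Lip\big(Q_n\psi|_{U_n}\big)\le e^{n/20}+\tfrac12\Lip\psi.
\]
\end{prop}

\begin{lem}\label{lem:gal}
Let $s\ge t_0$, and let $v$ solve \eqref{gal} on $[s,s+\tau_n]$ with $v_s=\Pi_L\mu_s$ and with the same noise as $\mu$. Then
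\[
\E\big[\mathbf 1_{\zeta>s+\tau_n}\|\mu_{s+\tau_n}-v_{s+\tau_n}\|\big]\le Ce^{-rn^2/2}.
\]
\end{lem}

We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm:SF}]
Take $n_0$ so large that Proposition \ref{prop:window} holds for $n\ge n_0$, and that the times
\[
s_{n_0}=t_0,\qquad s_{n+1}=s_n+\tau_n
\]
converge to some $s_\infty<t_1$. Then $\PP(\zeta\le s_\infty)\le\eta$. Let $\Phi$ be a Lipschitz function of finitely many Fourier coefficients, with $|\Phi|\le1$.

\step{Step 1. A Lipschitz substitute for the semigroup.} Fix $\bar n>n_0$. On $\{f\in L^2:\int f=1\}$ define $\psi_{\bar n}=\Phi$ and, for $n_0\le n<\bar n$,
\[
\psi_n(f)=(\theta_n\,Q_n\psi_{n+1})(\Pi_{L_n}f),\qquad \theta_n(v)=\big(1-e^{n/20}\dist(v,\Pi_{L_n}\cS)\big)_+.
\]
Then $|\psi_n|\le1$. The cutoff $\theta_n$ vanishes outside $U_n$ and has Lipschitz constant at most $e^{n/20}$. By Proposition \ref{prop:window}, $\Lip\psi_n\le2e^{n/20}+\frac12\Lip\psi_{n+1}$. Hence
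\begin{equation}\label{lip}
\Lip\psi_n\le5e^{n/20}+2^{n-\bar n}\Lip\Phi.
\end{equation}

\step{Step 2. Comparison with the true solution.} Let $a_n=\E[\mathbf 1_{\zeta>s_n}\psi_n(\mu_{s_n})]$. On $\{\zeta>s_n\}$ we have $\theta_n(\Pi_{L_n}\mu_{s_n})=1$. If $v$ is the solution in Lemma \ref{lem:gal} with $s=s_n$, conditioning on $\cF_{s_n}$ therefore gives $a_n=\E[\mathbf 1_{\zeta>s_n}\psi_{n+1}(v_{s_{n+1}})]$. It follows that
\[
|a_n-a_{n+1}|\le\PP(s_n<\zeta\le s_{n+1})+Ce^{-rn^2/2}\Lip\psi_{n+1}.
\]
Enlarge $n_0$, independently of $\Phi$ and $\bar n$, so that $5C\sum_{n\ge n_0}e^{(n+1)/20-rn^2/2}\le\eta$. Sum over $n$ and use \eqref{lip}. Removing the indicator functions from $a_{n_0}$ and $a_{\bar n}$ costs at most $2\eta$. We obtain
\begin{equation}\label{tele}
\big|\E\Phi(\mu_{s_{\bar n}})-\E\psi_{n_0}(\mu_{t_0})\big|\le4\eta+C2^{-\bar n}\Lip\Phi.
\end{equation}

\step{Step 3. Conclusion.} The function $\psi_{n_0}$ depends only on the frequencies $|k|\le L_{n_0}$, and each Fourier coefficient is Lipschitz for $\cW_1$. By \eqref{stab} and \eqref{lip}, the solutions starting from $\mu$ and $\nu$ satisfy
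\[
|\E\psi_{n_0}(\mu_{t_0})-\E\psi_{n_0}(\nu_{t_0})|\le C_{t,\eta}\big(1+2^{-\bar n}\Lip\Phi\big)\cW_2(\mu,\nu).
\]
Apply \eqref{tele} to both solutions and let $\bar n\to\infty$. By continuity of the paths,
\[
|P_{s_\infty}\Phi(\mu)-P_{s_\infty}\Phi(\nu)|\le8\eta+C_{t,\eta}\cW_2(\mu,\nu).
\]
The right side no longer involves $\Lip\Phi$. By the Stone--Weierstrass theorem, our test functions are dense in the unit ball of $C(\cP)$. This proves the estimate at time $s_\infty$. It persists at time $t\ge s_\infty$ because Markov kernels contract the total variation norm.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gal}]
We work on $\{\zeta>s\}$ and up to time $\zeta$. There $\cB(\mu)=\tilde\cB(\mu)$, and $q=\mu-\Pi_L\mu$ satisfies $\|q\|_{H^1}\le Ce^{-rL/2}$. The error $z=\Pi_L\mu-v$ vanishes at time $s$ and solves
\[
dz=\Pi_L\big(\cA(z+q)+\tilde\cB(\mu)-\tilde\cB(v)\big)\,dt+\sum_j\Pi_LG_j(z+q)\,dW^j.
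\]
Apply It\^o's formula to $\|z\|^2$ and use \eqref{coercive} with $\omega=0$. Since $\tilde\cB$ is Lipschitz from $L^2$ to $H^{-1}$, the drift is at most
\[
-\tfrac32\kappa\|\na z\|^2+C\|z\|_{H^1}\big(\|z\|+\|q\|_{H^1}\big)+C\|q\|_{H^1}^2\le C\|z\|^2+Ce^{-rL}.
\]
Gronwall's inequality for the stopped process and the identity $\mu-v=z+q$ finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:window}]
We shall apply Theorem \ref{thm:horm} to \eqref{gal}, identifying $1+E_n$ with $E_n$. We take $\Pi=\Pi_N$ and
\[
\alpha=\frac1{100},\qquad\Lambda=L^{d+3},\qquad T=\Lambda^{-20},\qquad M=\lceil C_2N\rceil,
\]
where $C_2$ is fixed in Step 1. With $r_n=n^{-11/10}$, so that $r_nL=n^{9/10}$, let
\[
\cG=\Big\{v\in1+E_n:\ \|v\|_{r_n}\le2R,\quad\|v\|_{C^2}\le2R,\quad v\ge\frac1{2R}\Big\}.
\]
The dimension of $E_n$ is $O(L^d)$, and the coefficients in (A1) are $O(L^2)$. The cutoff $\chi$ equals $1$ within distance $1$ of $\cG$. Thus (A1) holds and $M^2\le\Lambda$ for large $n$. All the $o(1)$ terms below tend to zero uniformly as $n\to\infty$.

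\step{Step 1. The bracket condition.} Let $v\in\cG$, and let $\phi\in E_n$ satisfy $\|\phi\|=1$ and $\|\Pi_N\phi\|\ge\alpha/4$. Put $Y=\na(-\Delta)^{-1}\Pi_N\phi$, so that $-\na\cdot Y=\Pi_N\phi$ and $\|Y\|\le1$. The function $1/v$ is bounded in $C^2$ in terms of $R$. Hence one of its Fej\'er means $q$, of an order depending only on $R$, satisfies
\[
\|qv-1\|_{L^\infty}+\|\na(qv)\|_{L^\infty}\le\alpha^2/100,\qquad \|q\|_{L^\infty}\le2R.
\]
The field $X=qY$ has degree at most $2N$, and $G_Xv=\Pi_N\phi-\na\cdot((qv-1)Y)$. Therefore
\[
\langle\phi,G_Xv\rangle\ge\frac{\alpha^2}{16}-\frac{\alpha^2}{100}\ge\frac{\alpha^2}{20}.
\]
Expand $X$ by Lemma \ref{lem:lie}. We obtain a constant $C_2$ and a word $w$ such that
\begin{equation}\label{word}
|w|\le C_2N,\qquad|\langle\phi,G_{\sigma_w}v\rangle|\ge C_2^{-N}.
\end{equation}

Up to sign, $G_{\sigma_w}$ is an iterated commutator of the $G_j$, hence a signed sum of $2^{|w|-1}$ products of $|w|$ factors. The bracket $V_w$ of the noise fields of \eqref{gal} is the same expression with each $G_j$ replaced by $\Pi_LG_j$. Each $G_j$ raises the degree by at most $k_0$, and $k_0|w|\le L/2$. So the two expressions agree on $\Pi_{L/2}v$. On the remainder $v-\Pi_{L/2}v$, each of them has norm at most
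\[
(CL)^{|w|}\,2Re^{-r_nL/2}\le\exp\big(Cn^{4/5}\log n-\tfrac12n^{9/10}\big)=o(C_2^{-N}).
\]
By \eqref{word}, $|\langle\phi,V_w(v)\rangle|\ge\frac12C_2^{-N}\ge\Lambda^{-M}$. This is (A2).

\step{Step 2. The solution stays in $\cG$ up to time $T$.} Let $v_0\in U_n$. Write $v_0=\Pi_Lf+g$ with $f\in\cS$ and $\|g\|\le e^{-n/20}$. On trigonometric polynomials of degree at most $L$,
\[
\|\cdot\|_{r_n}\le e^{n^{9/10}}\|\cdot\|,\qquad\|\cdot\|_{C^2}\le CL^{2+d/2}\|\cdot\|.
\]
Since $r_n\le r$, it follows that $\|v_0\|_{r_n}\le R+o(1)$ and $\|v_0-f\|_{C^2}=o(1)$. As long as $\|v\|_{r_n}\le2R$, Lemma \ref{lem:weights} bounds the coefficients of \eqref{gal} by $CL^2$ in the norm $\|\cdot\|_{r_n}$. Doob's inequality for the stopped process gives
\[
\PP\Big(\sup_{s\le T}\|v_s-v_0\|_{r_n}\ge\Lambda^{-1}\Big)\le C\Lambda^2L^4T=o(1).
\]
Outside this event, $\|v_s-f\|_{C^2}=o(1)$ and $v_s\in\cG$ for all $s\le T$.

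\step{Step 3. Removing the low modes.} By mollification we may assume that $\psi\in C_b^1$. Fix a unit vector $\xi\in E_n$. Apply Theorem \ref{thm:horm} to the image of $\psi$ under the semigroup of \eqref{gal} at time $\tau_n-T$. By the Markov property,
\begin{equation}\label{grad}
|\pa_\xi Q_n\psi(v_0)|\le\Lambda^{C_0M}+\Lip\psi\;\E\|\xi_{\tau_n}\|.
\end{equation}
Here $\xi_s$ solves, on $[T,\tau_n]$, the linearized equation
\[
d\xi_s=\Pi_L\big(\cA\xi_s+D\tilde\cB(v_s)\xi_s\big)\,ds+\sum_j\Pi_LG_j\xi_s\,dW^j.
\]
Its initial value $\xi_T=\rho$ is $\cF_T$-measurable, with $\E\|\rho\|^2\le2$ and $\E\|\Pi_N\rho\|^2\le4\alpha^2$. The first term in \eqref{grad} is at most $\exp(Cn^{4/5}\log n)\le e^{n/20}$.

\step{Step 4. Damping the high modes.} Set
\[
y(s)=\E\|\xi_s\|^2,\qquad y_-(s)=\E\|\xi_s\|^2_{-5/N}.
\]
Use \eqref{coercive} with $\omega=0$ and with $\omega=-5|k|/N$, together with the bound $\|D\tilde\cB(v)\xi\|_{H^{-1}}\le C\|\xi\|$. This gives
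\[
y'\le-\kappa\,\E\|\na\xi_s\|^2+Cy,\qquad y_-'\le Cy.
\]
In particular $y\le3$ on $[T,\tau_n]$. Since $e^{-5}<\alpha$, we have $y_-(T)\le6\alpha^2$, and hence $y_-\le7\alpha^2$ on $[T,\tau_n]$. The generalized Poincar\'e inequality reads
\[
\|\na\xi\|^2\ge\frac{N^2}{25}\big(\|\xi\|^2-\|\Pi_{N/5}\xi\|^2\big)\ge\frac{N^2}{25}\big(\|\xi\|^2-e^2\|\xi\|_{-5/N}^2\big).
\]
Consequently $y'\le-\frac{\kappa N^2}{25}(y-7e^2\alpha^2)+C$. Since $N^2\tau_n=n^{1/10}\to\infty$ and $T\le\tau_n/2$, we get
\[
y(\tau_n)\le7e^2\alpha^2+o(1)\le\tfrac14.
\]
Thus $\E\|\xi_{\tau_n}\|\le1/2$ in \eqref{grad}. As $U_n$ is convex, the proposition follows.
\end{proof}

\section{Exponential Ergodicity}\label{sec:erg}

\begin{Thm}\label{thm:erg}
Assume \textup{(B)} and \textup{(H)}, and let $\kappa>0$. The semigroup $(P_t)$ has a unique invariant probability measure $\pi$, and there are $C,\gamma>0$ such that
\[
\sup_{\mu\in\cP}\|P_t(\mu,\cdot)-\pi\|_{\TV}\le Ce^{-\gamma t},\qquad t\ge0.
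\]
The support of $\pi$ is $\cP$, and $P_t(\mu,\cdot)$ is equivalent to $\pi$ for all $t>0$ and $\mu\in\cP$.
\end{Thm}

We combine Theorem \ref{thm:SF} with the following irreducibility property.

\begin{prop}\label{prop:irr}
For every $t>0$, $\mu\in\cP$ and nonempty open set $U\subset\cP$, we have $P_t(\mu,U)>0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:erg}]
We follow the classical arguments of Doeblin and Khasminskii. By Theorem \ref{thm:SF}, there is a nonempty open set $U$ such that $\|P_1(\nu,\cdot)-P_1(\nu',\cdot)\|_{\TV}\le1$ for $\nu,\nu'\in U$. The function $P_1(\cdot,U)$ is continuous and positive on the compact space $\cP$, so its minimum $p$ is positive. Each $P_1(\mu,\cdot)$ is then a convex combination of two probability measures, one of which has weight $p$ and is carried by $U$. Hence
\[
\|P_2(\mu,\cdot)-P_2(\mu',\cdot)\|_{\TV}\le p+2(1-p)=2-p\qquad\text{for all }\mu,\mu'\in\cP.
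\]
So $P_2$ contracts the total variation distance between probability measures by the factor $1-p/2$. Its unique fixed point $\pi$ is invariant for every $P_t$, because $P_t$ commutes with $P_2$. The exponential estimate follows.

Suppose that $P_t(\mu,A)>0$ for some Borel set $A$. Let $t'>0$ and $0<s<\min(t,t')$. The continuous function $P_s(\cdot,A)$ is not identically zero, so it is positive on a nonempty open set. By Proposition \ref{prop:irr} at time $t'-s$, we get $P_{t'}(\nu,A)>0$ for every $\nu$. All the transition probabilities are therefore equivalent. They are equivalent to their average $\pi$, which has full support.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:irr}]
By Proposition \ref{prop:reg}, the support of $P_t(\mu,\cdot)$ contains a smooth positive density $f$. The set $U$ also contains such a density $g$.

\step{Step 1. A deterministic control.} Let $\mathcal H$ be the set of finite compositions of the flows $e^{s\sigma_j}$, $s\in\R$. Its closure $\overline{\mathcal H}$ for uniform convergence is stable under composition. By the Trotter and commutator product formulas, the smooth fields whose flows lie in $\overline{\mathcal H}$ form a Lie algebra. By (H), they include all trigonometric polynomial fields. (Stronger results of this type appear in \cite{AC}.)

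Following Moser \cite{Mos}, put $f_s=(1-s)f+sg$ and $Y_s=f_s^{-1}\na\Delta^{-1}(f-g)$ for $0\le s\le1$. Then $\pa_sf_s+\na\cdot(f_sY_s)=0$, so the time-one map of $Y_s$ pushes $f$ to $g$. Approximating $Y_s$ in $C^1$ by trigonometric polynomial fields that are piecewise constant in $s$, we see that this map is in $\overline{\mathcal H}$. Hence there is $\Psi\in\mathcal H$ with $\Psi_\#f\in U$. It is the time-one map of $\dot x=\sum_j\sigma_j(x)\dot h^j$ for some piecewise linear path $h$ with $h(0)=0$.

\step{Step 2. Performing the control in a short time.} Consider \eqref{SDE} on $[0,\delta]$ with initial law $\nu$ and with $W_s$ replaced by $W_s+h(s/\delta)$. Call its solution $(\tilde X,\tilde\mu)$. The total variation of the added path does not depend on $\delta$. All the other terms of the equation have bounded coefficients. Gronwall's inequality therefore gives
\[
\E\,\cW_2(\tilde\mu_\delta,\Psi_\#\nu)^2\le\E|\tilde X_\delta-\Psi(\tilde X_0)|^2\le C_h\delta,
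\]
uniformly in $\nu$. By the Cameron--Martin theorem, the law of $\tilde\mu_\delta$ is equivalent to $P_\delta(\nu,\cdot)$. So there is an open neighborhood $O$ of $f$ such that $P_\delta(\nu,U)>0$ for all $\nu\in O$ and all small $\delta$.

Since $P_t(\mu,O)>0$ and the paths are continuous, $P_{t-\delta}(\mu,O)>0$ for small $\delta$. The Markov property gives $P_t(\mu,U)>0$.
\end{proof}

\section{Uniform Propagation of Chaos}\label{sec:chaos}

In this section $N$ is the number of particles. Given independent Brownian motions $B^1,\dots,B^N$, independent of $W$, consider
\[
dX^i_t=b(X^i_t,\mu_t^N)\,dt+\sqrt{2\kappa}\,dB_t^i+\sum_j\sigma_j(X^i_t)\circ dW^j_t,\qquad\mu^N_t=\frac1N\sum_{i=1}^N\delta_{X^i_t}.
\]

\begin{Thm}\label{thm:chaos}
Under the assumptions of Theorem \ref{thm:erg}, there are $C,\theta>0$ with the following property. For every $N$, every deterministic initial configuration, and every $\Phi:\cP\to[-1,1]$ that is $1$-Lipschitz for $\cW_1$,
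\[
\sup_{t\ge0}\big|\E\Phi(\mu_t^N)-P_t\Phi(\mu^N_0)\big|\le CN^{-\theta}.
\]
Consequently, $|\E\Phi(\mu_t^N)-\int\Phi\,d\pi|\le C(N^{-\theta}+e^{-\gamma t})$.
\end{Thm}

\begin{proof}
We begin with the usual coupling estimate on bounded time intervals.

\step{Step 1. Finite times.} Let $\mu_t$ start from $\mu_0^N$. Let $\bar X^i$ solve the equation of $X^i$, from the same point, with $\mu_t$ in place of $\mu^N_t$. Denote the empirical measure of the $\bar X^i$ by $\bar\mu^N_t$. Given $W$, the $\bar X^i_t$ are independent and the average of their laws is $\mu_t$. Each Fourier coefficient of $\bar\mu_t^N-\mu_t$ thus has second moment at most $1/N$, and
\[
\E\|\bar\mu_t^N-\mu_t\|_{H^{-d}}^2\le C/N.
\]
By smoothness of the kernels,
\[
|b(x,\mu_t^N)-b(x,\mu_t)|\le\frac CN\sum_i|X^i_t-\bar X^i_t|+C\|\bar\mu^N_t-\mu_t\|_{H^{-d}}.
\]
It\^o's formula and Gronwall's inequality yield $\frac1N\sum_i\E|X^i_t-\bar X^i_t|^2\le Ce^{Ct}/N$. Mollifying Lipschitz test functions shows that $\cW_1(\nu,\nu')\le C\|\nu-\nu'\|_{H^{-d}}^{1/d}$. Altogether,
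\begin{equation}\label{finite}
\big|\E\Phi(\mu_t^N)-P_t\Phi(\mu_0^N)\big|\le Ce^{Ct}N^{-1/(2d)}.
\end{equation}

\step{Step 2. Large times.} For $t\ge T$, apply \eqref{finite} on $[t-T,t]$, conditionally on the configuration at time $t-T$. By Theorem \ref{thm:erg}, both $P_T\Phi(\mu^N_{t-T})$ and $P_t\Phi(\mu_0^N)$ lie within $Ce^{-\gamma T}$ of $\int\Phi\,d\pi$. Hence the quantity to be estimated is at most $Ce^{CT}N^{-1/(2d)}+Ce^{-\gamma T}$. For $t\le T$ this bound follows directly from \eqref{finite}. It remains to take $T=c\log N$ with $c$ small.
\end{proof}

\appendix

\section{A Quantitative H\"ormander Estimate}\label{app:horm}

This appendix is independent of the rest of the paper, and all its constants are absolute. Let $\alpha=1/100$, and let $\Lambda$ and $M$ be positive integers with $M^2\le\Lambda$. On a Euclidean space $E$ consider the It\^o equation
\begin{equation}\label{fd}
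du=F(u)\,ds+\sum_{j=1}^mV_j(u)\,dW^j.
\end{equation}
For a polynomial vector field $V$, let $[V]$ be the sum of the norms of the symmetric multilinear maps that define its homogeneous parts. For $1\le j\le m$ put $\cL_jV=DV\,V_j-DV_j\,V$. For a word $w=(j_0,\dots,j_q)$ put $V_w=\cL_{j_q}\cdots\cL_{j_1}V_{j_0}$.

We are given a closed set $\cG\subset\{|u|\le\Lambda-1\}$ and an orthogonal projection $\Pi$ of $E$. We assume the following.
\begin{enumerate}
\item[(A1)] We have $\dim E\le\Lambda$ and $m<\Lambda$. The fields $V_j$ are affine, with $[V_j]\le\Lambda$. The field $F$ is smooth, its derivatives of each order are bounded, and $\|DF\|,\|D^2F\|\le\Lambda$ on $E$. On $\{\dist(u,\cG)<1\}$ it coincides with a polynomial $F_0$ of degree at most two with $[F_0]\le\Lambda$.
\item[(A2)] For every $u\in\cG$ and every unit vector $\phi$ with $|\Pi\phi|\ge\alpha/4$, there is a word $w$ such that $|w|\le M$ and $|\langle\phi,V_w(u)\rangle|\ge\Lambda^{-M}$.
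\end{enumerate}

\begin{Thm}\label{thm:horm}
There are absolute constants $\Lambda_0$ and $C_0$ with the following property. Assume \textup{(A1)} and \textup{(A2)}, with $\Lambda\ge\Lambda_0$, and put $T=\Lambda^{-20}$. Let $u_0\in\cG$ satisfy
\[
\PP(u_s\in\cG\text{ for all }s\le T)\ge1-\alpha^2.
\]
Then for every unit vector $\xi$ there is an $\cF_T$-measurable vector $\rho$, with $\E|\rho|^2\le2$ and $\E|\Pi\rho|^2\le4\alpha^2$, such that for all $\psi\in C^1_b(E)$,
\[
\big|\pa_\xi\E\psi(u_T)-\E[D\psi(u_T)\rho]\big|\le\Lambda^{C_0M}\sup|\psi|.
\]
Here $\pa_\xi$ is the derivative with respect to $u_0$ in the direction $\xi$.
\end{Thm}

Let $J_s$ be the Jacobian of $u_0\mapsto u_s$. Set $K_s=J_s^{-1}$ and $A_j=DV_j$, so that
\[
dJ=DF(u)J\,ds+\sum_jA_jJ\,dW^j,\qquad dK=-K\Big(DF(u)-\sum_jA_j^2\Big)ds-\sum_jKA_j\,dW^j.
\]
The Burkholder--Davis--Gundy and Gronwall inequalities show that, for each fixed $q$, all large $\Lambda$ and all $u_0\in\cG$,
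\begin{equation}\label{short}
\Big\|\sup_{s\le T}\big(|u_s-u_0|+\|J_s-I\|+\|K_s-I\|\big)\Big\|_{L^q(\Omega)}\le\Lambda^{-1}.
\end{equation}
Only finitely many values of $q$ will be used. The reduced Malliavin matrix is
\[
\cC_t=\sum_j\int_0^tK_sV_j(u_s)\otimes K_sV_j(u_s)\,ds.
\]

We need the inequality of Carbery and Wright \cite[Theorem 8]{CW}. If $Z\ne0$ is a real polynomial of degree at most $D$ in finitely many independent standard Gaussian variables, then
\begin{equation}\label{CW}
\PP(|Z|<\epsilon\,\E|Z|)\le C_*D\,\epsilon^{1/D},
\end{equation}
where $C_*$ is absolute. It extends to any $Z$ in the sum of the Wiener chaoses of order at most $D$. Indeed, the conditional expectations of $Z$ given finitely many Gaussian coordinates are such polynomials, and they converge to $Z$ almost surely and in $L^1$.

We first treat a single direction.

\begin{lem}\label{lem:one}
Assume \textup{(A1)} and \textup{(A2)} with $\Lambda$ large, and put $h=\Lambda^{-40}$. If $u_0\in\cG$, $|\phi|=1$ and $|\Pi\phi|\ge\alpha/4$, then
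\[
\PP\big(\langle\cC_h\phi,\phi\rangle\ge\Lambda^{-400M}\big)\ge\tfrac12.
\]
\end{lem}

\begin{proof}
Let $w=(j_0,\dots,j_q)$ be the word given by (A2) for $u_0$ and $\phi$. Put
\[
y(t)=\langle\phi,K_tV_{j_0}(u_t)\rangle,\qquad p=100M.
\]
It suffices to bound $\int_0^hy^2$ from below.

\step{Step 1. Stochastic Taylor expansion.} Let $\zeta$ be the first time at which $|u_s-u_0|=1/2$ or $\|K_s\|=2$. By \eqref{short}, $\PP(\zeta\le h)\le1/10$. Write $dW^0=ds$. Up to time $\zeta$, It\^o's formula gives $d(KV(u))=\sum_{i=0}^mK\,(\cL_iV)(u)\,dW^i$, where
\[
\cL_0V=DV\,F_0-DF_0\,V+\sum_{j=1}^m\Big(\tfrac12D^2V(V_j,V_j)+A_j^2V-A_j\,DV\,V_j\Big).
\]
Each $\cL_i$ raises the degree by at most one. By (A1), $[\cL_iV]\le\Lambda^5[V]$ whenever $\deg V\le\Lambda$.

For $I=(i_1,\dots,i_l)\in\{0,\dots,m\}^l$ with $l\le p$, put $V^I=\cL_{i_1}\cdots\cL_{i_l}V_{j_0}$. Then $|V^I(u)|\le\Lambda^{6l+2}$ for $|u|\le\Lambda$. Iterating It\^o's formula, we find $y=P+\mathcal R$ on $[0,\zeta]$, where
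\begin{align*}
P(t)&=\sum_{l<p}\ \sum_{|I|=l}\langle\phi,V^I(u_0)\rangle\int_{0<s_1<\dots<s_l<t}dW^{i_1}_{s_1}\cdots dW^{i_l}_{s_l},\\
\mathcal R(t)&=\sum_{|I|=p}\int_{0<s_1<\dots<s_p<t}\mathbf 1_{s_1\le\zeta}\,\langle\phi,K_{s_1}V^I(u_{s_1})\rangle\,dW^{i_1}_{s_1}\cdots dW^{i_p}_{s_p}.
\end{align*}
Each integration multiplies the supremum over $[0,h]$ of the $L^2(\Omega)$ norm by at most $h^{1/2}$. There are at most $\Lambda^p$ terms in $\mathcal R$. Hence
\begin{equation}\label{rem}
\E\int_0^h\mathcal R^2\,dt\le\big(2\Lambda^{7p+2}h^{p/2}\big)^2\le\Lambda^{-24p}.
\end{equation}

\step{Step 2. The mean square of the polynomial part.} In $P(t)$, carry out the integrations with respect to time, and group the terms according to the sequence $\beta=(\beta_1,\dots,\beta_l)$ of nonzero letters of $I$. This gives
\[
P(t)=\sum_\beta\int_{0<s_1<\dots<s_l<t}f_\beta(s_1,s_2-s_1,\dots,t-s_l)\,dW^{\beta_1}_{s_1}\cdots dW^{\beta_l}_{s_l}.
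\]
Each $f_\beta$ is a deterministic polynomial of degree less than $p$. A block of $a$ consecutive zeros in $I$ contributes the factor $x^a/a!$, where $x$ is the corresponding time gap. Therefore $f_\beta(0)=\langle\phi,V^\beta(u_0)\rangle$. For $\beta=(j_q,\dots,j_1)$, this number is $\langle\phi,V_w(u_0)\rangle$.

Terms with different $\beta$ are orthogonal in $L^2(\Omega)$. Keep only $\beta=(j_q,\dots,j_1)$, and let $\ell=h/(q+1)$. By It\^o's isometry, the random variable $Z=\int_0^hP^2\,dt$ satisfies
\[
\E Z\ge\int_{x_i>0,\ x_0+\dots+x_q<h}f_\beta(x)^2\,dx\ge\int_{[0,\ell]^{q+1}}f_\beta(x)^2\,dx.
\]
Expanding in Legendre polynomials shows that $f(0)^2\le p^2\ell^{-1}\int_0^\ell f^2$ for a polynomial $f$ of one variable and of degree less than $p$. Apply this in each of the $q+1\le M$ variables. Since $\ell/p^2\ge\Lambda^{-43}$, we obtain
\[
\E Z\ge\Lambda^{-43M}\Lambda^{-2M}\ge\Lambda^{-p}.
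\]

\step{Step 3. Anti-concentration.} The variable $Z$ lies in the sum of the chaoses of order at most $2p$. By \eqref{CW} with $\epsilon=\Lambda^{-2p}$,
\[
\PP(Z<\Lambda^{-3p})\le2C_*p/\Lambda\le1/10.
\]
By \eqref{rem}, the probability that $\int_0^h\mathcal R^2>10\Lambda^{-24p}$ is at most $1/10$. So, with probability at least $7/10$, we have $\zeta>h$ and
\[
\|y\|_{L^2(0,h)}\ge\Lambda^{-3p/2}-\sqrt{10}\,\Lambda^{-12p}\ge\Lambda^{-2p}.
\]
Since $4p=400M$, the lemma is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:horm}]
Let $\lambda=\Lambda^{-401M}$ and $\delta=\frac14\Lambda^{-400M}$. Put $\Gamma_i=\lambda I+\cC_{ih}$ for $0\le i\le i_*$, where $i_*=T/h=\Lambda^{20}$. We call $\Gamma_i$ \emph{deficient} if there is a unit vector $\phi$ with $|\Pi\phi|\ge\alpha$ and $\langle\Gamma_i\phi,\phi\rangle<\delta$.

\step{Step 1. From one direction to all directions.} Let $S_i$ be the event that $\Gamma_i$ is deficient, and that $u_s\in\cG$ and $\|K_s-I\|\le\alpha/2$ for all $s\le ih$. These events decrease with $i$. Let $D_i=\{\det\Gamma_{i+1}\ge2\det\Gamma_i\}$. We claim that
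\begin{equation}\label{double}
\PP(D_i\,|\,\cF_{ih})\ge\tfrac12\qquad\text{on }S_i.
\end{equation}

Indeed, $\Gamma_{i+1}=\Gamma_i+K_{ih}\,\cC'_h\,K_{ih}^*$, where $\cC'_h$ is the reduced Malliavin matrix of the solution restarted from $u_{ih}$. The increments of $W$ after time $ih$ are independent of $\cF_{ih}$, so we may treat $u_{ih}$, $K_{ih}$ and $\Gamma_i$ as fixed. Choose $\phi$ as in the definition of deficiency. The vector $\phi'=K_{ih}^*\phi$ satisfies $1/2\le|\phi'|\le2$ and $|\Pi\phi'|\ge\alpha/2\ge\alpha|\phi'|/4$. By Lemma \ref{lem:one}, with probability at least $1/2$,
\[
\langle\Gamma_{i+1}\phi,\phi\rangle\ge\langle\Gamma_i\phi,\phi\rangle+\delta\ge2\langle\Gamma_i\phi,\phi\rangle.
\]
In that case the eigenvalues of $\Gamma_i^{-1/2}\Gamma_{i+1}\Gamma_i^{-1/2}$ are all at least $1$, and one of them is at least $2$. This proves \eqref{double}.

The determinant cannot double many times. It is nondecreasing in $i$, and $\E\|\cC_T\|\le1$ by \eqref{short}. By Jensen's inequality,
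\[
\sum_{i<i_*}\PP(D_i)\le\E\log_2\frac{\det\Gamma_{i_*}}{\det\Gamma_0}\le\Lambda\log_2(1+\lambda^{-1})\le\Lambda^2.
\]
Together with \eqref{double}, this gives $i_*\PP(S_{i_*})\le\sum_{i<i_*}\PP(S_i)\le2\Lambda^2$. By \eqref{short} and the hypothesis on $u_0$, the matrix $\Gamma=\Gamma_{i_*}$ therefore satisfies
\begin{equation}\label{deficient}
\PP(\Gamma\text{ is deficient})\le2\alpha^2.
\end{equation}

\step{Step 2. The residual.} We use the regularized inverse of \cite{HM06}. Put $\rho_0=\lambda\Gamma^{-1}\xi$ and $\rho=J_T\rho_0$. Then
\[
|\rho_0|\le1,\qquad\langle\Gamma\rho_0,\rho_0\rangle=\lambda\langle\xi,\rho_0\rangle\le\lambda.
\]
Suppose that $\Gamma$ is not deficient and that $|\Pi\rho_0|>\alpha$. Testing with $\rho_0/|\rho_0|$ gives $\langle\Gamma\rho_0,\rho_0\rangle\ge\delta\alpha^2>\lambda$, a contradiction. So \eqref{deficient} implies $\E|\Pi\rho_0|^2\le3\alpha^2$. By \eqref{short}, $\E|\rho|^2\le2$ and $\E|\Pi\rho|^2\le4\alpha^2$.

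\step{Step 3. Integration by parts.} Let $\mathcal D$ denote the Malliavin derivative. Set $Z^j_s=K_sV_j(u_s)$, so that $\mathcal D^j_su_t=J_tZ^j_s$ for $s\le t$. Define the control
\[
g^j_s=\langle Z^j_s,\Gamma^{-1}\xi\rangle,\qquad0\le s\le T.
\]
The derivative of $u_T$ in the direction $g$ is $J_T\cC_T\Gamma^{-1}\xi=J_T\xi-\rho$. By the duality formula \cite[Section 1.3]{Nua},
\[
\pa_\xi\E\psi(u_T)-\E[D\psi(u_T)\rho]=\E[\psi(u_T)\,\mathbf I(g)],
\]
where $\mathbf I(g)$ is the Skorokhod integral of $g$. It satisfies
\[
\E\,\mathbf I(g)^2\le\E\int_0^T|g_s|^2\,ds+\E\int_0^T\!\!\int_0^T|\mathcal D_{s'}g_s|^2\,ds\,ds'.
\]

For $s\ge s'$, the matrix $\mathcal D^j_{s'}K_s$ solves the same linear equation as $K_s$, with initial value $-K_{s'}A_j$ and source term $-K_sD^2F(u_s)\mathcal D^j_{s'}u_s$. By (A1), \eqref{short} and Gronwall's inequality, $Z^j_s$ and $\mathcal D_{s'}Z^j_s$ are bounded by $\Lambda^C$ in $L^6(\Omega)$. Finally,
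\[
\|\Gamma^{-1}\|\le\lambda^{-1},\qquad\mathcal D\Gamma^{-1}=-\Gamma^{-1}(\mathcal D\cC_T)\Gamma^{-1}.
\]
H\"older's inequality gives $\E\,\mathbf I(g)^2\le\Lambda^C\lambda^{-4}$, which completes the proof.
\end{proof}

\section{Lie Algebra Computations}\label{app:lie}

We show that the qualitative condition (H) implies a quantitative one, and we then verify the example of Remark \ref{rem:example}. We compute with complex vector fields and take real parts at the end.

\begin{lem}\label{lem:lie}
Under \textup{(H)}, there is $C_1$ such that every trigonometric polynomial vector field $X$ of degree at most $N$, where $N\ge1$, can be written as
\[
X=\sum_{|w|\le C_1N}c_w\sigma_w,\qquad\sum_w|c_w|\le C_1^N\|X\|.
\]
\end{lem}

\begin{proof}
By the Jacobi identity, $\ad\sigma_w$ is a signed sum of $2^{|w|-1}$ products of $|w|$ operators $\ad\sigma_j$. In particular, the $\sigma_w$ span the Lie algebra. By (H), each of the finitely many fields $e^{\ii k\cdot x}\pa_a$ with $|k|_\infty\le2$ is a combination of them. Taking the bracket with one of these fields therefore increases the length of the words by at most $C$, and multiplies the sum of the absolute values of the coefficients by at most $C$.

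Let $|k|_\infty\ge3$. Choose $l=\pm e_j$ such that $k\cdot l=|k|_\infty$. Then
\[
\big[e^{\ii l\cdot x}\,l\cdot\na,\ e^{\ii(k-l)\cdot x}\pa_a\big]=\ii\big(|k|_\infty-1-\delta_{aj}\big)\,e^{\ii k\cdot x}\pa_a.
\]
The scalar factor has modulus at least $1$, and $|k-l|_1=|k|_1-1$. By induction, $e^{\ii k\cdot x}\pa_a$ is a combination of words of length at most $C(1+|k|_1)$, whose coefficients have absolute sum at most $C^{1+|k|_1}$. It remains to add up the $O(N^d)$ Fourier components of $X$.
\end{proof}

\begin{lem}
The two fields of Remark \ref{rem:example} satisfy \textup{(H)}.
\end{lem}

\begin{proof}
Let $\mathfrak g$ be the complex Lie algebra that they generate. The operator $\ad\sigma_1$ multiplies the Fourier component of frequency $k$ by $\ii\sigma_1\cdot k$, and these numbers are distinct. Hence $\mathfrak g$ contains every Fourier component of the field \eqref{example}. These components are multiples of
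\[
e^{\pm\ii x_j}\pa_j,\qquad e^{\pm2\ii x_j}\pa_j,\qquad e^{\pm\ii(a+2)x_j}\pa_a\quad(a\ne j).
\]
The identities
\[
[e^{\ii px_j}\pa_j,e^{\ii qx_j}\pa_j]=\ii(q-p)e^{\ii(p+q)x_j}\pa_j,\qquad[e^{\ii px_j}\pa_j,e^{\ii qx_j}\pa_a]=\ii q\,e^{\ii(p+q)x_j}\pa_a\quad(a\ne j)
\]
show that $e^{\ii px_j}\pa_a\in\mathfrak g$ for all $p\in\ZZ$ and all $j,a$. Finally, for $l\ne a$,
\[
[e^{\ii px_l}\pa_j,\ e^{\ii k\cdot x}\pa_a]=\ii k_j\,e^{\ii(k+pe_l)\cdot x}\pa_a.
\]
So if $k\ne0$ and $e^{\ii k\cdot x}\pa_a\in\mathfrak g$, we may change any coordinate of $k$ other than the $a$-th at will. To reach a given frequency $k\ne0$, start from $k_ae_a$ if $k_a\ne0$, and otherwise from any nonzero $k_je_j$. Then insert the remaining coordinates one at a time.
\end{proof}

\end{document}
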